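# Empirical Optimal Transport in Two Dimensions: The Constant Term of the Expected Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We expand the expected squared Wasserstein distance between two samples of size $n$, and between a sample and its population law, on a two-dimensional ground space. The error is polynomially smaller than $1/n$. In particular, the quadratic random assignment problem in the unit square has expected cost $(2\pi)^{-1}\log n+\mathrm{const}+O(n^{-\delta})$. The constant is the sum of a universal number and an explicit spectral invariant. This proves the planar expansion conjectured by Caracciolo, Lucibello, Parisi and Sicuro. For closed surfaces, smooth convex domains and rectangles it also proves the dependence on the domain predicted by Benedetto et al.

The proof regularizes the transport problem, analyses the sensitivity of its optimality conditions and linearizes its solution. Non-uniform densities are covered as well.

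***MSC subject classification*** Primary: 60D05, 49Q22, 62G20. Secondary: 90C31, 58J50.

## 1 Introduction

The optimal matching of random points has been studied for four decades in probability, computer science and statistical physics (Ajtai et al., 1984; Leighton and Shor, 1989; Caracciolo et al., 2014). In statistics, its expected cost is the bias of the empirical optimal transport (OT) cost when the two population laws agree.

Throughout, the ground space $(\mathcal X,d)$ is one of the following:

- a connected closed smooth Riemannian surface;
- a compact convex planar domain with smooth boundary;
- a rectangle.

Its area is $V=\mathrm{vol}(\mathcal X)$. We fix a probability measure $P=\rho\,\mathrm{vol}$ with smooth positive density $\rho$, which is assumed constant for rectangles. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent with law $P$, and let $P_n,Q_n$ be the empirical measures of the two samples. We treat the one-sample case ($j=1$, $b_n=P$) and the two-sample case ($j=2$, $b_n=Q_n$) together and study
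$$
\mathcal C_n(P):=n\,\mathbb E\,W_2^2(P_n,b_n). \tag{1.1}
$$
For $j=2$ this is the expected assignment cost $\mathbb E\min_\sigma\sum_i d^2(X_i,Y_{\sigma(i)})$, with the minimum taken over permutations. For the uniform law on $\mathbb T=\mathbb R^2/\mathbb Z^2$ we write $\mathcal C_n(\mathbb T)$.

The growth rate $\log n$ of (1.1) goes back to Ajtai et al. (1984). On the basis of a formal linearization of the Monge–Ampère equation and of simulations, Caracciolo et al. (2014) conjectured for $j=2$ that
$$
\mathcal C_n(\mathbb T)=\frac{\log n}{2\pi}+\mathrm{const}+o(1). \tag{1.2}
$$
Benedetto et al. (2021) predicted that, on other surfaces of unit area, the constant changes only through a regularized trace of the inverse Laplacian.

The leading term was established by Ambrosio, Stra and Trevisan (2019) and extended to non-uniform densities by Ambrosio, Goldman and Trevisan (2022). Less is known about the remainder. In the one-sample case, Ambrosio and Glaudo (2019) bounded it by $O(\sqrt{\log n\log\log n})$, and Goldman, Huesmann and Otto (2023) obtained $O(\log\log n)$ on the torus. Recent work treats other cost exponents (Armegioiu et al., 2026), distinct population laws (Xu, 2026) and the fluctuations of the cost (Feng and Mordant, 2026). To our knowledge, even boundedness of the remainder has been open.

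Our main result (Theorem 3.4) states that
$$
\mathcal C_n(P)=\frac{j}{4\pi}\int_{\mathcal X}\log(n\rho)\,d\mathrm{vol}+\gamma_jV+jK_P+O(n^{-\delta}). \tag{1.3}
$$
The numbers $\gamma_1,\gamma_2$ and $\delta>0$ depend on neither $\mathcal X$ nor $P$, and
$$
K_P:=\lim_{t\to\infty}\Big\{\sum_{0<\omega_k\le t}\frac1{\omega_k}-\frac V{4\pi}\log t\Big\}. \tag{1.4}
$$
Here $0=\omega_0<\omega_1\le\cdots$ are the eigenvalues of $L=-\rho^{-1}\mathrm{div}(\rho\nabla\,\cdot)$, with Neumann conditions if there is a boundary.

The strategy comes from Klatt, Tameling and Munk (2018). On a fixed finite space, they use a regularizer to make OT strictly convex, linearize the optimality conditions, and pass the sampling error through the resulting linear map. We make two changes. First, we regularize the marginal constraints, so that the linearized system becomes $L+2\lambda$ and distant regions decouple. Second, since the number of support points grows, we replace the implicit function theorem by sensitivity bounds that do not depend on this number.

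The linearization is not applied to the cost itself. That cost contains a contribution from the scale of neighbouring points, where the problem is nonlinear. We apply it only to the *difference* between the regularized and the non-regularized cost. The regularized cost is local, so it cancels when two ground spaces are compared. Comparing tori of different areas then shows that the remainder in (1.2) is a Cauchy sequence.

Section 2 contains the deterministic sensitivity analysis. Section 3 derives the stochastic expansions and (1.3). Section 4 evaluates $K_P$ for the classical ground spaces. All proofs are in Appendix A.

## 2 Sensitivity Analysis for Transport with Penalized Marginals

Put $c=d^2/2$, and let $a,b$ be non-zero finite measures on $\mathcal X$. A *plan* is a finite non-negative measure $\pi$ on $\mathcal X^2$ whose marginals have the form $\pi_1=fa$ and $\pi_2=gb$. For $\lambda>0$ define
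$$
T_\lambda(a,b):=\min_\pi\Big\{\int c\,d\pi+\frac1{2\lambda}\int(f-1)^2da+\frac1{2\lambda}\int(g-1)^2db\Big\}. \tag{2.1}
$$
This is an entropy-transport problem in the sense of Liero, Mielke and Savaré (2018). For probability measures, $T_\lambda\le T_0:=W_2^2/2$.

With the notation $\bar t=\min(t,1/\lambda)$, let
$$
h(t):=\min_{f\ge0}\Big\{ft+\frac{(f-1)^2}{2\lambda}\Big\}=\bar t-\frac\lambda2\bar t^{\,2}. \tag{2.2}
$$
The minimum is attained at $f=h'(t)=1-\lambda\bar t$. The function $h$ is concave and non-decreasing, and $h=(1-h'^2)/(2\lambda)$.

**Definition 2.1 (Solution).** Two functions $\varphi,\psi$ on $\mathcal X$ are *conjugate* if $\varphi(x)=\min_y\{c(x,y)-\psi(y)\}$ and $\psi(y)=\min_x\{c(x,y)-\varphi(x)\}$. Their *contact set* is
$$
\Gamma=\{(x,y):\varphi(x)+\psi(y)=c(x,y)\}.
$$
A *solution* $(\pi,\varphi,\psi)$ consists of a conjugate pair and a plan supported in $\Gamma$ with $f=h'(\varphi)$ and $g=h'(\psi)$. For $\lambda=0$ we require $f=g=1$.

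The letter $C$ denotes constants that depend only on $(\mathcal X,P)$.

**Theorem 2.2.** *Let $\lambda>0$.*

1. *A solution exists. For every solution, $\pi$ minimizes (2.1), we have $|\varphi|,|\psi|\le1/\lambda+C$, and $(\varphi,\psi)$ attains the maximum in*
$$
T_\lambda(a,b)=\max\Big\{\int h(\varphi)da+\int h(\psi)db:\ \varphi,\psi\text{ continuous},\ \varphi(x)+\psi(y)\le c(x,y)\Big\}. \tag{2.3}
$$

2. *The map $\lambda\mapsto T_\lambda(a,b)$ is locally Lipschitz, and for almost every $\lambda$*
$$
-\partial_\lambda T_\lambda(a,b)=\tfrac12\int\bar\varphi^2da+\tfrac12\int\bar\psi^2db. \tag{2.4}
$$

3. *Let $a=a'+w\delta_x$, where $w>0$ and $a'\ne0$ is finitely supported. Let primes denote a solution for $(a',b)$. Then*
$$
w\,h(\varphi'(x))\le T_\lambda(a,b)-T_\lambda(a',b)\le w\,h(\varphi(x)), \tag{2.5}
$$
$$
\int|f-f'|\,da'+\int|g-g'|\,db\le wf(x). \tag{2.6}
$$

4. *In the same situation, $x\mapsto T_\lambda(a'+w\delta_x,b)$ is Lipschitz. For almost every $x$ its gradient is $\int\nabla_xc(x,y)\,\pi(\{x\}\times dy)$.*

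The first statement is standard duality. Bounds like (2.5) underlie the variance estimates of del Barrio and Loubes (2019), and (2.6) is an $L^1$ contraction principle, compare Jacobs, Kim and Tong (2022). By (2.6), adding one observation changes the optimal marginals by at most twice the mass it sends, however much the plan is rearranged.

### 2.1 Localization

The *energy* of a plan is the non-negative measure $\mathsf E$ on $\mathcal X$ given by
$$
\mathsf E(\theta)=\int\theta(x)c(x,y)\,d\pi+\frac1{2\lambda}\int\theta\,(f-1)^2da+\frac1{2\lambda}\int\theta\,(g-1)^2db .
$$
For an optimal plan its total mass is $T_\lambda(a,b)$.

Consider two problems (2.1) with the same $\lambda$, on spaces $(\mathcal X_1,d_1)$ and $(\mathcal X_2,d_2)$ that share a Borel subset $U$. Assume that their first measures agree on $U$, and that their second measures agree on $U$.

**Theorem 2.3.** *Let $\pi^1$ be any plan for the first problem with $g_1\le2$. Let $(\pi^2,\varphi,\psi)$ be a solution of the second with $|\psi|\le1/\lambda$. Suppose that $c_2\le(1+\beta)c_1$ on $U^2$ for some $\beta\ge0$. Let $\theta\colon U\to[0,1]$ be $\ell$-Lipschitz for both metrics, and extend it by zero. Assume that every pair $(x,y)$ in the support of either plan with $\theta(x)+\theta(y)>0$ lies in $U^2$. Then the two energies satisfy*
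$$
\mathsf E_2(\theta)\le(1+\beta)\,\mathsf E_1(\theta)+5\ell\lambda^{-1/2}\{\mathsf E_1(U)+\mathsf E_2(U)\}.
$$

Thus, on scales much larger than $\lambda^{-1/2}$, the energy is determined by the local data up to a small relative error.

## 3 Asymptotic Expansions

Let $e_0=1,e_1,\dots$ be real eigenfunctions of $L$ forming an orthonormal basis of $L^2(P)$. We write $\|\cdot\|$ for the norm of that space. Three known facts are used.

**(F1)** The counting function satisfies $|\#\{k\ge1:\omega_k\le t\}-Vt/(4\pi)|\le Ct^{3/4}$ for all $t\ge0$. This is a weak form of Weyl's law (Safarov and Vassiliev, 1997, Chapter 1). For rectangles it is a lattice point count. It implies that $\omega_k\asymp k$ and that the limit (1.4) exists.

**(F2)** We have $\|e_k\|_{C^2}\le C(1+k)^2$. This follows from elliptic regularity and the embedding $H^4\subset C^2$. For rectangles the eigenfunctions are explicit.

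**(F3)** For every $A>0$ there is $C_A$ such that $W_\infty(P_n,P)\le C_An^{-1/2}(\log n)^{3/4}$ with probability at least $1-C_An^{-A}$. This extension of the theorem of Leighton and Shor is due to García Trillos and Slepčev (2015) for Lipschitz domains and to García Trillos et al. (2020) for closed manifolds.

From now on, $\varepsilon>0$ is a sufficiently small numerical constant and $n\ge2$. Put
$$
\sigma_k:=\int e_k\,d(P_n-b_n),\qquad u_\lambda:=\sum_{k\ge1}\frac{\sigma_k}{\omega_k+2\lambda}\,e_k .
$$
Then $\sigma_0=0$ and $\mathbb E\sigma_k^2=j/n$ for $k\ge1$. In particular, $\mathbb E\|u_\lambda\|^2\le C/n$.

**Theorem 3.1.** *Let $n^{-\varepsilon}\le\lambda\le n^\varepsilon$, and let $(\pi,\varphi,\psi)$ be a measurably chosen solution for $(P_n,b_n)$. Then*
$$
\mathbb E\|\varphi-u_\lambda\|^2\le Cn^{-1-4\varepsilon}.
$$

The difficulty is that the optimality conditions involve the slope of $\varphi$ only at the sample points, and this slope is correlated with their positions. We resolve this by integrating by parts in the position of one observation at a time. The error is controlled by (2.5) and (2.6).

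### 3.1 Removing the Regularization

Let $\mathcal C_{n,\lambda}(P):=2n\,\mathbb E\,T_\lambda(P_n,b_n)$. The derivative (2.4) involves the potentials but not their gradients, so Theorem 3.1 suffices to evaluate it.

**Theorem 3.2.** *Uniformly in $1\le\lambda\le n^\varepsilon$,*
$$
\mathcal C_n(P)-\mathcal C_{n,\lambda}(P)=j\Big\{\frac V{4\pi}\log(2\lambda)+K_P\Big\}+O(\lambda^{-1/4}).
$$

### 3.2 Changing the Ground Space

Near a point $z$, a sample from $P$ resembles a uniform sample of size $m(z):=\lfloor n\rho(z)\rfloor$ on $\mathbb T$. Theorem 2.3 turns this into a statement about costs.

**Theorem 3.3.** *For $\lambda=n^{\varepsilon/2}$, as $n\to\infty$,*
$$
\mathcal C_{n,\lambda}(P)=\int_{\mathcal X}\mathcal C_{m(z),\lambda}(\mathbb T)\,d\mathrm{vol}(z)+O(\lambda^{-1/4}\log^2n).
$$

Combining the last two theorems eliminates $\lambda$ and gives the main result.

**Theorem 3.4.** *There are numerical constants $\gamma_1,\gamma_2\in\mathbb R$ and $\delta>0$ such that, for every $(\mathcal X,P)$ as in Section 1 and $j\in\{1,2\}$,*
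$$
\Big|\,n\,\mathbb E\,W_2^2(P_n,b_n)-\frac j{4\pi}\int_{\mathcal X}\log(n\rho)\,d\mathrm{vol}-\gamma_jV-jK_P\Big|\le Cn^{-\delta}.
$$

**Remark 3.5 (Scope).** We obtain no closed form for $\gamma_j$, and we have not optimized $\delta$. The predictions of Caracciolo et al. (2014) for dimensions three and higher are not addressed. Neither are surfaces with conical points or non-planar surfaces with boundary.

## 4 Explicit Constants

For uniform laws on spaces of unit area, Theorem 3.4 reads
$$
\mathcal C_n(P)=\frac j{4\pi}\log n+\gamma_j+jK_P+O(n^{-\delta}).
$$
By (F1), $K_P$ is the finite part of $\sum_{k\geq1}\omega_k^{-s}$ at $s=1$. This is the Kronecker mass used by Benedetto et al. (2021). Table 1 lists its classical values. There $\gamma_E$ is Euler's constant and $\eta$ is Dedekind's function.

**Table 1.** Spectral constants for unit area.

| Ground space | $K_P$ |
|---|---|
| Flat torus of modulus $\tau$ | $\frac1{2\pi}\{\gamma_E-\log(4\pi\sqrt{\operatorname{Im}\tau}\,\lvert\eta(\tau)\rvert^2)\}$ |
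| Square torus $\mathbb T$ ($\tau=i$) | $K_{\mathbb T}\approx-0.2270$ |
| Round sphere | $\frac1{4\pi}(2\gamma_E-1-\log4\pi)\approx-0.1891$ |
| Square | $K_{\mathbb T}+\frac{\log2}{2\pi}+\frac16\approx0.0500$ |

The first row is Kronecker's limit formula. The last two follow by inserting into (1.4) the eigenvalues $4\pi l(l+1)$, of multiplicity $2l+1$, and $\pi^2(k^2+l^2)$ with $k,l\ge0$.

**Corollary 4.1 (Square and torus).** *The expected quadratic assignment cost of two uniform samples of size $n$ in $[0,1]^2$ exceeds the corresponding cost on $\mathbb T$ by*
$$
\frac13+\frac{\log2}\pi+O(n^{-\delta}).
$$

## A Proofs

### A.1 Proof of Theorem 2.2

*Statement 1.* By (2.2), the objective of any plan in (2.1) is at least the objective of any feasible pair in (2.3). For a solution the two are equal. It therefore suffices to prove existence and the bound.

Since $h$ is non-decreasing, we may restrict (2.3) to conjugate pairs. These are uniformly Lipschitz and satisfy $|\varphi(x)+\psi(y)|\le C$. Moreover, $h$ is bounded above and tends to $-\infty$ at $-\infty$. Maximizing sequences are thus bounded, and the Arzelà–Ascoli theorem gives a conjugate maximizer $(\varphi,\psi)$.

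The feasible set is convex, so this pair also maximizes the linearized functional
$$
(\tilde\varphi,\tilde\psi)\mapsto\int\tilde\varphi\,h'(\varphi)\,da+\int\tilde\psi\,h'(\psi)\,db .
$$
Adding opposite constants shows that $h'(\varphi)a$ and $h'(\psi)b$ have equal mass. Kantorovich duality then provides a coupling of these measures supported in $\Gamma$.

If $\min\varphi>1/\lambda$ for a solution, then $\pi_1=0$. But $\psi\le-\varphi<0$ would give $\pi_2\neq0$. Hence $\min\varphi\le1/\lambda$, and likewise $\min\psi\le1/\lambda$. Together with $|\varphi(x)+\psi(y)|\le C$, this gives the bound.

*Statement 2.* As a function of $1/\lambda$, the value (2.1) is a minimum of affine functions, hence concave. Where it is differentiable, its derivative is the slope belonging to any optimal plan. Now use $f-1=-\lambda\bar\varphi$ and $g-1=-\lambda\bar\psi$.

*Statement 3.* Inserting each pair of potentials into the other dual problem gives (2.5).

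Let $S=\{\varphi>\varphi'\}$ and $S'=\{\psi<\psi'\}$. For $(u,v)$ in the support of $\pi$ we have $\varphi(u)-\varphi'(u)\ge\psi'(v)-\psi(v)$. Hence $\pi_2(S')\le\pi_1(S)$. The reverse pointwise inequality holds on the support of $\pi'$, so $\pi'_1(S)\le\pi'_2(S')$. Subtracting, and using that $h'$ is non-increasing, we get
$$
\int(g-g')_+db+\int(f'-f)_+da'\le wf(x).
$$
Exchanging the two solutions gives $\int(g'-g)_+db+\int(f-f')_+da'\le0$. This proves (2.6).

*Statement 4.* By statement 1, the maximum in (2.3) may be taken over a uniformly bounded, uniformly Lipschitz family. The value is therefore Lipschitz in $x$. By the theorems of Rademacher and Fubini, almost every $x$ has the following properties: it is an interior point, it is not an atom of $a'$, the value is differentiable at $x$, and $c(\cdot,y)$ is differentiable at $x$ for $b$-almost every $y$.

Move the atom, together with its part of the plan, to a nearby point $\tilde x$. The penalties do not change, so
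$$
T_\lambda(a'+w\delta_{\tilde x},b)-T_\lambda(a'+w\delta_x,b)\le\int\{c(\tilde x,y)-c(x,y)\}\,\pi(\{x\}\times dy).
$$
Both sides vanish at $\tilde x=x$ and are differentiable there. Their gradients must agree. ∎

### A.2 Proof of Theorem 2.3

Put $H=\int\theta h(\varphi)da+\int\theta h(\psi)db$ and $I_i=\int\{\theta(x)-\theta(y)\}\psi(y)\,d\pi^i$. All these integrals live on $U$ or $U^2$. Dual feasibility gives
$$
(1+\beta)\int\theta(x)c_1\,d\pi^1\ge\int\theta(x)\{\varphi(x)+\psi(y)\}\,d\pi^1=\int\theta\varphi f_1\,da+\int\theta\psi g_1\,db+I_1 .
$$
Adding the penalties and using (2.2), we obtain $(1+\beta)\mathsf E_1(\theta)\ge H+I_1$. For $\pi^2$ and $c_2$ the same computation holds with equality, so $\mathsf E_2(\theta)=H+I_2$.

The assumption on $\psi$ gives $g_2\le2$ and $\frac\lambda2\int_U\psi^2db\le\mathsf E_2(U)$. By the Cauchy–Schwarz inequality,
$$
|I_i|\le\ell\,\{2\mathsf E_i(U)\}^{1/2}\{4\mathsf E_2(U)/\lambda\}^{1/2}.
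$$
The claim follows. ∎

### A.3 Preliminary Estimates

We write $O^*(x)$ for a quantity bounded in modulus by $Cn^{C_0\varepsilon}x$, where $C_0$ is a numerical constant independent of $\varepsilon$ and of $(\mathcal X,P)$. Only finitely many such constants occur. We fix $\varepsilon$ so small that $(C_0+4)\varepsilon\le1/8$ for all of them, and we assume that $n$ is large.

Put $r=n^{-1/2}\log n$ and
$$
\mathcal G=\{W_\infty(P_n,P)\le r,\ W_\infty(b_n,P)\le r\}.
$$
By (F3), $\mathbb P(\mathcal G^c)\le Cn^{-10}$. On $\mathcal G$ we have $T_\lambda(P_n,b_n)\le2r^2$ for all $\lambda\ge0$.

For $n^{-\varepsilon}\le\lambda\le n^\varepsilon$, Theorem 2.2(1) bounds $\varphi,\psi,f,g$ and $h(\varphi)$ by $O^*(1)$ for all data. Consequently $\mathcal G^c$ contributes negligibly whenever we take expectations of estimates proved on $\mathcal G$. Let $P_n^i=P_n-\delta_{X_i}/n$. For these $\lambda$, (2.5) gives $T_\lambda(P_n^i,b_n)=O^*(1/n)$ on $\mathcal G$.

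**Lemma A.1.** *Let either $a=P_n$ and $0\le\lambda\le n^\varepsilon$, or $a=P_n^i$ and $n^{-\varepsilon}\le\lambda\le n^\varepsilon$. Put $s^2=r^2+(1+\lambda)T_\lambda(a,b_n)$. On $\mathcal G$ we have $s=O^*(n^{-1/2})$, and every solution for $(a,b_n)$ satisfies*
$$
\sup_\Gamma d+\mathrm{Lip}\,\varphi+\mathrm{Lip}\,\psi\le Cs^{1/2}, \tag{A.1}
$$
$$
\|\nabla\varphi\|^2\le Cs^2\log n,\qquad\|\varphi+\psi\|^2\le Cs^3\log n. \tag{A.2}
$$

*Proof.* The bound on $s$ was noted above. The rest is a monotonicity argument of the kind used by Bouchitté et al. (2007).

Balls of radius $t\le\operatorname{diam}\mathcal X$ have $P$-measure comparable to $t^2$. For $B=B(z,t)$ we have
$$
a(B)\ge P(B(z,t-r))-1/n,\qquad \pi_1(B)\ge a(B)-\{2\lambda T_\lambda(a,b_n)\,a(B)\}^{1/2}.
$$
Hence there is a constant $C_1$ such that $\pi_1(B(z,t))\ge t^2/C$ whenever $C_1s\le t\le\operatorname{diam}\mathcal X$.

Let $D(x)=\max\{d(x,y):(x,y)\in\Gamma\}$. Suppose that $D=D(x)\ge10C_1s$ is attained at $y$, and let $z$ be a midpoint of $x$ and $y$. If some $(x',y')\in\Gamma$ had both $d(x',z)\le D/10$ and $d(x',y')\le D/10$, then
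$$
\tfrac12D^2\le c(x,y)+c(x',y')\le c(x,y')+c(x',y)\le\tfrac12(0.7^2+0.6^2)D^2,
$$
which is false. Thus all mass leaving $B(z,D/10)$ travels at least $D/10$.

Let $\mathfrak c$ be the first marginal of the measure $c\,\pi$. We have shown that $\mathfrak c(B(x,D))\ge D^4/C$, while $\mathfrak c(\mathcal X)\le s^2$. It follows that $\sup D\le Cs^{1/2}$. It also follows, for $t\ge10C_1s$, that
$$
P(t\le D<2t)\le Ct^{-4}\int\mathfrak c(B(x,2t))\,dP(x)\le Cs^2t^{-2}.
$$
Summing over dyadic $t$ gives $\|D\|^2\le Cs^2\log n$.

For $(x,y)\in\Gamma$ and any $x'$,
$$
\varphi(x')-\varphi(x)\le c(x',y)-c(x,y)\le D(x)\,d(x,x')+c(x,x').
$$
Hence $|\nabla\varphi|\le D$ almost everywhere, and subdividing geodesics gives $\mathrm{Lip}\,\varphi\le\sup D$. In the same way $\mathrm{Lip}\,\psi\le\sup D$. Finally,
$$
0\ge\varphi(x)+\psi(x)\ge\psi(x)-\psi(y)\ge-D(x)\,\mathrm{Lip}\,\psi ,
$$
which gives the last bound. ∎

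Let $\mu\in\{P_n,b_n\}$ and let $e,v$ be Lipschitz functions. On $\mathcal G$, a coupling of $\mu$ and $P$ with displacement at most $r$ shows that
$$
\big|\,\|v\|_{L^2(\mu)}-\|v\|\,\big|\le r\,\mathrm{Lip}\,v,\qquad
\Big|\int ev\,d(\mu-P)\Big|\le r\,\{\|e\|_\infty\mathrm{Lip}\,v+\|v\|\,\mathrm{Lip}\,e\}. \tag{A.3}
$$
For solutions of the problem $(P_n,b_n)$ with $0\le\lambda\le n^\varepsilon$, Lemma A.1 therefore gives, on $\mathcal G$,
$$
\|\varphi\|_{L^2(P_n)}=\|\varphi\|+O^*(n^{-3/4}),\qquad\|\psi\|_{L^2(b_n)}=\|\varphi\|+O^*(n^{-3/4}). \tag{A.4}
$$
If also $\lambda\ge n^{-\varepsilon}$, then $\int\bar\varphi^2dP_n+\int\bar\psi^2db_n\le2T_\lambda/\lambda=O^*(1/n)$. Each potential is then $O^*(n^{-1/2})$ at some point, and by (A.1) it is $O^*(n^{-1/4})$ everywhere. Using (A.3) once more, we obtain on $\mathcal G$
$$
|\varphi|,|\psi|\le1/\lambda,\qquad\|\varphi\|+\|\psi\|=O^*(n^{-1/2}). \tag{A.5}
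$$
In particular, $\bar\varphi=\varphi$ and $\bar\psi=\psi$ there.

### A.4 Proof of Theorem 3.1

Write $T=T_\lambda(P_n,b_n)$ and $\Delta_i=T-T_\lambda(P_n^i,b_n)$. A superscript $i$ marks a solution for $(P_n^i,b_n)$, chosen as a measurable function of the data other than $X_i$.

*Step 1: The cost of one observation.* We claim that
$$
\mathbb E\,\frac1n\sum_i|n\Delta_i-\bar\varphi(X_i)|=O^*(n^{-3/4}). \tag{A.6}
$$
Since $\int|h(\varphi)-\bar\varphi|\,dP_n\le T$, we may replace $\bar\varphi$ by $h(\varphi)$. By (2.5),
$$
0\le h(\varphi(X_i))-n\Delta_i\le h(\varphi(X_i))-h(\varphi^i(X_i)).
$$
As $\varphi^i$ is independent of $X_i$, the expected average of the right side equals
$$
\frac1n\sum_i\mathbb E\Big[\int\{h(\varphi)-h(\varphi^i)\}\,dP_n+\int h(\varphi^i)\,d(P_n-P)\Big].
$$
We have $h(\varphi)-h(\varphi^i)=\{(f^i)^2-f^2\}/(2\lambda)$. By (2.6), the first integral is $O^*(1/n)$, including the contribution of the atom $X_i$. The second is $O^*(n^{-3/4})$ on $\mathcal G$ by (A.1). This proves (A.6).

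*Step 2: Integration by parts.* Let $N=\lceil n^{6\varepsilon}\rceil$ and fix $0\le k\le N$. Put $e=e_k$ and $\omega=\omega_k$. By (F1) and (F2), both $\omega$ and $\|e\|_{C^2}$ are $O^*(1)$. Define
$$
G=\int e\,d(\pi_1-\pi_2)-\frac\omega\lambda\int e\,d(P_n-\pi_1)=\int\{e(x)-e(y)\}\,d\pi-\omega\int e\bar\varphi\,dP_n .
$$
Let $G^i$ be the first expression with $P_n^i,\pi^i$ in place of $P_n,\pi$. It does not depend on $X_i$. By (2.6), $G-G^i=O^*(1/n)$ for all data. The second expression and the Cauchy–Schwarz inequality give $G=O^*(n^{-1/2})$ on $\mathcal G$.

Now set
$$
Z_i=\langle\nabla e(X_i),\nabla_{X_i}T\rangle-\omega\,e(X_i)\Delta_i .
$$
Every Lipschitz function $v$ satisfies $\int\langle\nabla e,\nabla v\rangle\,dP=\omega\int ev\,dP$. We apply this to $\Delta_i$ as a function of $X_i$, whose gradient is $\nabla_{X_i}T$. It shows that $Z_i$ has conditional mean zero given the other observations. Hence $\mathbb E[Z_iG^i]=0$, and
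$$
\mathbb EG^2=\mathbb E\Big[G\Big(G-\sum_iZ_i\Big)\Big]+\sum_i\mathbb E[Z_i(G-G^i)]. \tag{A.7}
$$

By Theorem 2.2(4), almost surely
$$
\sum_iZ_i=\int\langle\nabla e(x),\nabla_xc(x,y)\rangle\,d\pi-\omega\sum_ie(X_i)\Delta_i .
$$
Where it exists, $-\nabla_xc(x,y)$ is the initial velocity of a shortest geodesic that runs from $x$ to $y$ in unit time. Taylor's formula along this geodesic gives
$$
|e(x)-e(y)-\langle\nabla e(x),\nabla_xc(x,y)\rangle|\le\|\nabla^2e\|_\infty\,c(x,y).
$$
Together with (A.6), this yields $\mathbb E|G-\sum_iZ_i|=O^*(n^{-3/4})$. Theorem 2.2(4) and (A.6) also give
$$
\mathbb E\sum_i|Z_i|\le O^*(1)\Big\{\mathbb E\int d(x,y)\,d\pi+\mathbb E\int|\bar\varphi|\,dP_n+n^{-3/4}\Big\}=O^*(n^{-1/2}).
$$
The two terms in (A.7) are therefore $O^*(n^{-5/4})$ and $O^*(n^{-3/2})$. Thus $\mathbb EG^2=O^*(n^{-5/4})$.

*Step 3: The linearized system.* On $\mathcal G$, (A.5) gives
$$
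\pi_1-\pi_2=P_n-b_n-\lambda\varphi P_n+\lambda\psi b_n .
$$
Write $\varphi_k=\int e_k\varphi\,dP$. By (A.1)–(A.3) and (A.5),
$$
G=\sigma_k-(\omega_k+\lambda)\int e_k\varphi\,dP_n+\lambda\int e_k\psi\,db_n=\sigma_k-(\omega_k+2\lambda)\varphi_k+O^*(n^{-3/4}).
$$
Since $N$ and $1/\lambda$ are $O^*(1)$, Step 2 implies
$$
\sum_{k=0}^N\mathbb E\Big(\varphi_k-\frac{\sigma_k}{\omega_k+2\lambda}\Big)^2=O^*(n^{-5/4}).
$$
For the remaining modes, (A.2) gives on $\mathcal G$
$$
\sum_{k>N}\varphi_k^2\le\frac{\|\nabla\varphi\|^2}{\omega_{N+1}}\le Cn^{-1-5\varepsilon}\log^3n .
$$
The corresponding tail of $u_\lambda$ has expected squared norm at most $C/(nN)$. All three bounds are $O(n^{-1-4\varepsilon})$. ∎

### A.5 Proof of Theorem 3.2

Let $\lambda_0=n^{-\varepsilon}$, and abbreviate $T_t=T_t(P_n,b_n)$. Take a solution for the parameter $0$, normalized by $\int\varphi\,dP=0$. On $\mathcal G$, (A.2) gives $\|\varphi\|^2\le\|\nabla\varphi\|^2/\omega_1\le Cr^2\log n$.

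Insert this pair into (2.3) with parameter $\lambda_0$. Using $h(t)\ge t-\lambda_0t^2/2$ and (A.4), we obtain
$$
0\le\mathbb E(T_0-T_{\lambda_0})\le Cn^{-1-\varepsilon}\log^3n .
$$

For a parameter $t\in[\lambda_0,\lambda]$, (A.4) and (A.5) show that the right side of (2.4) has expectation $\mathbb E\|\varphi\|^2+O^*(n^{-5/4})$. By Theorem 3.1 and the Cauchy–Schwarz inequality, this equals
$$
\mathbb E\|u_t\|^2+O(n^{-1-2\varepsilon})=\frac jn\sum_{k\ge1}(\omega_k+2t)^{-2}+O(n^{-1-2\varepsilon}).
$$
We integrate over $[\lambda_0,\lambda]$. Extending the integral of the series to $[0,\lambda]$ changes it by $O(\lambda_0)$. Hence
$$
\mathcal C_n(P)-\mathcal C_{n,\lambda}(P)=j\sum_{k\ge1}\Big(\frac1{\omega_k}-\frac1{\omega_k+2\lambda}\Big)+O(n^{-\varepsilon}\log^3n).
$$

Let $\mathcal R(t)=\#\{k\ge1:\omega_k\le t\}-Vt/(4\pi)$. Partial summation and (1.4) show that the last series equals
$$
K_P+\frac V{4\pi}\log(2\lambda)-\int_0^\infty\frac{\mathcal R(t)}{(t+2\lambda)^2}\,dt .
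$$
By (F1) the integral is $O(\lambda^{-1/4})$. Since $\lambda\le n^\varepsilon$, the error $n^{-\varepsilon}\log^3n$ is also $O(\lambda^{-1/4})$. ∎

### A.6 Proof of Theorem 3.3

Put $R=\lambda^{-1/4}$, so that $R^{-1}\lambda^{-1/2}=R$. Multiplying both measures by a constant multiplies plans and energies by that constant and leaves the potentials unchanged. Let $\mathsf E$ be the energy of a solution for $(nP_n,nb_n)$. Then $2\,\mathbb E\,\mathsf E(\mathcal X)=\mathcal C_{n,\lambda}(P)$. The total energy is always at most $Cn$, and on $\mathcal G$ it is at most $2\log^2n$.

*Step 1: Small sets carry little energy.* On $\mathcal G$ there is a coupling of $nP_n$ and $nb_n$ with displacement at most $2r$. For a Borel set $S$, apply Theorem 2.3 with this coupling as $\pi^1$, and with $U=\mathcal X$, $\beta=0$ and $\theta=(1-d(\cdot,S)/R)_+$. The condition on $\psi$ holds by (A.5). We obtain
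$$
\mathsf E(S)\le C\{P(d(\cdot,S)\le2R)+R\}\log^2n\qquad\text{on }\mathcal G. \tag{A.8}
$$
In particular, $\mathsf E(S)\le CR\log^2n$ if $S$ is a ball of radius $3R$ or the $3R$-neighbourhood of the boundary.

*Step 2: Charts.* Let $\mathcal X'$ be the set of points at distance more than $2R$ from the boundary. For a closed surface, $\mathcal X'=\mathcal X$. Fix $z\in\mathcal X'$ and put
$$
U_z=B(z,2R),\qquad m=m(z),\qquad\theta_z=(1-d(\cdot,z)/R)_+ .
$$
In normal coordinates $(x_1,x_2)$ at $z$, the measure $nP$ has a density $mJ$ on $U_z$, where $J=1+O(R)$ and $|\nabla J|\le C$. The map
$$
\Phi(x_1,x_2)=\Big(\int_0^{x_1}J(t,x_2)\,dt,\ x_2\Big)
$$
has Jacobian $J$ and differential $I+O(R)$. We use it to identify $U_z$ with a subset of $\mathbb T$. Under this identification, $nP$ becomes exactly $m$ times Lebesgue measure, and distances change by a factor $1+O(R)$.

*Step 3: Coupling.* Consider the problem on $\mathbb T$ with sample size $m$, the same $\lambda$, and both measures multiplied by $m$. Since $m\asymp n$, Section A.3 and Step 1 apply to it as well. Let $\mathsf E'$ be its energy. We choose its solution by translating the data by an independent uniform vector, selecting a solution, and translating back. Then $\mathbb E\,\mathsf E'$ is translation invariant, so it equals $\frac12\mathcal C_{m,\lambda}(\mathbb T)$ times Lebesgue measure.

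For each sample, the numbers of points falling in $U_z$ in the two problems are binomial, with the same mean and with success probabilities $O(R^2)$. A binomial law with success probability $p$ is within total variation distance $p$ of the Poisson law with the same mean (Barbour and Hall, 1984). Given their number, the points in $U_z$ have the same law in both problems. We can therefore couple the data so that they agree on $U_z$ outside an event of probability $O(R^2)$.

Suppose that the data agree and that both good events occur. By (A.1), both plans move mass by at most $O^*(n^{-1/4})\le R/2$. Together with (A.5), this verifies the assumptions of Theorem 2.3 in both directions. Hence
$$
|\mathsf E(\theta_z)-\mathsf E'(\theta_z)|\le CR\,\{\mathsf E(U_z)+\mathsf E'(U_z)\}.
$$
If both good events occur but the data disagree, the left side is at most $CR\log^2n$ by (A.8).

The Lebesgue integral of $\theta_z$ on $\mathbb T$ is $v_R(1+O(R))$, where $v_R=\pi R^2/3$. Also $\mathcal C_{m,\lambda}(\mathbb T)\le C\log^2n$. Taking expectations gives
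$$
\Big|\mathbb E\,\mathsf E(\theta_z)-\tfrac12v_R\,\mathcal C_{m(z),\lambda}(\mathbb T)\Big|\le CR\,\mathbb E\,\mathsf E(U_z)+CR^3\log^2n. \tag{A.9}
$$

*Step 4: Averaging.* Integrate (A.9) over $z\in\mathcal X'$ and divide by $v_R$. By Fubini's theorem the right side becomes $O(R\log^2n)$.

The function $x\mapsto v_R^{-1}\int_{\mathcal X'}\theta_z(x)\,d\mathrm{vol}(z)$ is bounded by $C$. It equals $1+O(R)$ outside the $3R$-neighbourhood of the boundary. By Step 1, the first term on the left thus becomes $\frac12\mathcal C_{n,\lambda}(P)+O(R\log^2n)$. In the second term, replacing $\mathcal X'$ by $\mathcal X$ costs $O(R\log^2n)$, because $\mathrm{vol}(\mathcal X\setminus\mathcal X')\le CR$. ∎

### A.7 Proof of Theorem 3.4

Let $\lambda=n^{\varepsilon/2}$ and $\delta=\varepsilon/10$. For large $n$ we have $\lambda\le m(z)^\varepsilon$ for all $z$. We apply Theorem 3.2 to $P$ with sample size $n$ and to $\mathbb T$ with sample size $m(z)$, and insert both into Theorem 3.3. The terms $\log(2\lambda)$ cancel, and
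$$
\mathcal C_n(P)=\int_{\mathcal X}\mathcal C_{m(z)}(\mathbb T)\,d\mathrm{vol}(z)+j(K_P-VK_{\mathbb T})+O(n^{-\delta}). \tag{A.10}
$$

The constants in the proof of (A.10) enter only through (F1)–(F3), the gap $\omega_1$, the diameter, bounds on the density, the volumes of balls and boundary layers, and the charts. By scaling, they are uniform over square tori of area $V\in[1,2]$ carrying the uniform law.

For such a torus, squared distances are multiplied by $V$ and eigenvalues are divided by $V$. Therefore
$$
\mathcal C_n(P)=V\mathcal C_n(\mathbb T),\qquad K_P=VK_{\mathbb T}+\frac V{4\pi}\log V .
$$
Given integers $n/2\le m\le n$, choose $V=n/m$. Then $m(z)=m$, and (A.10) becomes
$$
\mathcal C_n(\mathbb T)-\mathcal C_m(\mathbb T)=\frac j{4\pi}\log\frac nm+O(n^{-\delta}).
$$

Put $\alpha_n=\mathcal C_n(\mathbb T)-\frac j{4\pi}\log n$. Summing the last estimate along $m,2m,4m,\dots$ gives $|\alpha_n-\alpha_m|\le Cm^{-\delta}$ for all $n\ge m$. Hence $\alpha_n$ converges at rate $n^{-\delta}$. Define
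$$
\gamma_j:=\lim_{n\to\infty}\alpha_n-jK_{\mathbb T}.
$$
For general $(\mathcal X,P)$ we now have, uniformly in $z$,
$$
\mathcal C_{m(z)}(\mathbb T)=\frac j{4\pi}\log(n\rho(z))+\gamma_j+jK_{\mathbb T}+O(n^{-\delta}).
$$
Substituting this into (A.10) proves the theorem. ∎
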